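\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,top=3.5cm,right=3cm,bottom=3.5cm]{geometry}

\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\gn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\allowdisplaybreaks[4]

\newtheorem{thrm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\begin{center}
{\Large\textbf{Borel summability of the self-dual $\Phi^4$ QFT-model\\[0.5ex]
on four-dimensional Moyal space}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

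\vspace*{2ex}\hrule\vspace*{2ex}

\noindent\textbf{Abstract}\\
The planar sector of the self-dual $\Phi^4$-model on four-dimensional Moyal
space is known exactly. This paper treats the whole model, with all topologies
and at any finite deformation parameter. We prove that, for small coupling
constant in a sector of opening larger than $\pi$, every renormalised Schwinger
function converges when the cut-off is removed, and that the limit is the Borel
sum of the renormalised ribbon graph expansion. The sector depends neither on
the Schwinger function nor on the mass or the deformation parameter. For positive
coupling the limits are moments of a probability measure with non-trivial
four-point cumulant.

The proof needs no multi-scale expansion of the functional integral. The planar
solution serves as an ansatz in a linear interpolation problem, and the
Schwinger functions are recovered from this problem through a Fredholm Pfaffian.

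\vspace*{2ex}\hrule\vspace*{2ex}

\noindent Keywords: noncommutative QFT, constructive field theory, Borel
summability, matrix models

\section{Introduction}

In two and three dimensions the Schwinger functions of the $\Phi^4$-model are
the Borel sums of their perturbation series \cite{EMS,MS}. In four dimensions
the model is trivial at positive coupling \cite{ADC}, while its planar graphs
can be summed for the asymptotically free sign \cite{tH,Riv84,PS}. The
$\Phi^4$-model on four-dimensional Moyal space with harmonic propagation is
renormalisable to all orders \cite{GW05}, and its $\beta$-function vanishes at
the self-dual point \cite{DGMR}. It has therefore long been a leading candidate
for a just renormalisable bosonic theory that can be constructed and identified
with its perturbation series \cite{RivNC,Wang}.

In the matrix basis the self-dual model has the action
$V\,\Tr(E\Phi^2+\frac\lambda4\Phi^4)$. Here $V>0$ is the deformation parameter,
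and $E$ has the eigenvalues $\frac{n}{\sqrt V}+\frac{\mu^2}{2}$ with
multiplicity $n=1,2,\dots$. We allow any $\mu^2\ge0$. A rescaling of $\Phi$
removes $V$ from the action and turns the eigenvalues into
$n+\frac12\sqrt V\mu^2$. We list these numbers with multiplicity as
$e_1\le e_2\le\dots$, so that
\begin{align}\label{spec}
e_j\ge\sqrt j,\qquad e_{j+1}\le 2e_j .
\end{align}
The first inequality is where the dimension enters. With cut-off $N$ and
$E=\mathrm{diag}(e_1,\dots,e_N)$, the renormalised action for self-adjoint
$N{\times}N$-matrices and its Schwinger functions are
\begin{align}
\mathcal S_N[\Phi]&=Z_N\,\Tr\Big(\big(E-\tfrac{\lambda}{2}m_N\big)\Phi^2\Big)
+\frac\lambda4Z_N^2\,\Tr(\Phi^4),\label{action}\\
G_N(\lambda)&=\frac{\int d\Phi\;\Phi_{\sa_1\sbb_1}\cdots\Phi_{\sa_k\sbb_k}\,
e^{-\mathcal S_N[\Phi]}}{\int d\Phi\;e^{-\mathcal S_N[\Phi]}} .\label{G}
\end{align}

Most earlier work concerns the limit $V\to\infty$ and the formal expansion
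around it. The planar two-point function obeys a closed equation \cite{GW14},
which was solved for general spectra in \cite{GHW19,SW}. For four-dimensional
Moyal space, Grosse, Hock and Wulkenhaar \cite{GHW20} expressed the solution
through a hypergeometric function. A conjectural solution at every genus is
proposed in \cite{HLW}. At finite $V$ the two-dimensional model has been
constructed, by the loop vertex expansion together with Borel summability
\cite{Wang} and by stochastic quantisation \cite{SWW}. Both papers are presented
as preparations for four dimensions, where the sum over all genera cannot be
expected to converge. Our main result settles the four-dimensional case at
small coupling.

\begin{thrm}\label{main}
There is an absolute constant $\lambda_0>0$ with the following property. Let
$\mathbb S=\{0<|\lambda|<\lambda_0,\ |\arg\lambda|<\frac{3\pi}{5}\}$. For every
$V>0$ and $\mu^2\geq0$ there are holomorphic functions $m_N(\lambda)$ and
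$Z_N(\lambda)$ on $\mathbb S$, with $m_N$ real and $Z_N$ positive for
$\lambda>0$, such that the following holds for every choice of the indices in
\eqref{G}.
\begin{enumerate}
\item[(i)] $G_N$ extends holomorphically to $\mathbb S$. There is a constant
$C_*$ such that, for all large $N$, all $l\ge0$ and all $\lambda\in\mathbb S$,
\begin{align}\label{gevrey}
\Big|G_N(\lambda)-\sum_{j<l}G_{N,j}\lambda^j\Big|\le C_*^{\,l+1}\,l!\,|\lambda|^l .
\end{align}
The $G_{N,j}$ are the coefficients of the ribbon graph expansion of
\eqref{action}.
\item[(ii)] The limits $G_j=\lim_{N\to\infty}G_{N,j}$ and
$G=\lim_{N\to\infty}G_N$ exist, the latter locally uniformly on $\mathbb S$.
The series $B(t)=\sum_jG_jt^j/j!$ converges near $0$ and continues analytically
along $\mathbb R_+$, and
\[
G(\lambda)=\frac1\lambda\int_0^\infty dt\;e^{-t/\lambda}B(t)\qquad
\text{for }\ \mathrm{Re}\,\frac1\lambda>\frac1{\lambda_0}.
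\]
\item[(iii)] For $0<\lambda<\lambda_0$ the limits $G(\lambda)$ are the moments
of a probability measure on infinite self-adjoint matrices. The fourth cumulant
of $\Phi_{11}$ is $-6\lambda/(2e_1)^4+O(\lambda^2)$. Hence the measure is not
Gaussian, except possibly for a discrete set of $\lambda$ which does not
accumulate at $0$.
\end{enumerate}
\end{thrm}

The counterterms are defined in \eqref{s} and \eqref{Z}. They begin with
$m_N=2\sum_{j\le N}e_j^{-1}+O(\lambda)$ and
$Z_N=1+\lambda\sum_{j\le N}e_j^{-2}+O(\lambda^2)$. The coupling constant is not
renormalised.

The paper is organised as follows. In sec.~\ref{sec:red} we write the Schwinger
functions as eigenvalue integrals, using a formula of Eynard and Prats Ferrer.
In sec.~\ref{sec:planar} we estimate the planar solution uniformly in $N$. The
central step is sec.~\ref{sec:lin}, where the planar solution turns an auxiliary
determinantal model into a linear equation with small kernel. In
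sec.~\ref{sec:Z} we remove the modes one at a time and find the wave function
renormalisation. Sec.~\ref{sec:Pf} returns from the auxiliary model to the
$\Phi^4$-model, and sec.~\ref{sec:proof} completes the proof. Two appendices
contain the calculus of remainder estimates and a Pfaffian identity.

\section{Reduction to an eigenvalue integral}\label{sec:red}

\subsection{Recalling earlier results}

Let $\Delta(y)=\prod_{i<j}(y_j-y_i)$. Given complex numbers $x_1,\dots,x_k$ and
$w_1,\dots,w_k$, define for permutations $\pi,\pi'$ of $\{1,\dots,k\}$
\begin{align}
M(x,y)_{\pi\pi'}&=\prod_{r=1}^k\Big(\delta_{\pi(r),\pi'(r)}
+\frac{\lambda/2}{(x-x_r)(y-w_{\pi(r)})}\Big),\label{M}\\
F_{\pi\pi'}(Y)&=\prod_{(r_1\dots r_l)}\Big(\delta_{l,1}
+\Tr\prod_{i=1}^l\frac\lambda2\,(E-x_{r_i})^{-1}(Y-w_{\pi(r_i)})^{-1}\Big).\nonumber
\end{align}
The outer product in the second line runs over the cycles of $\pi'^{-1}\pi$.

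\begin{thrm}[{\cite[secs.~4 and 5]{EPF}}]\label{thm:EPF}
The $k!{\times}k!$-matrices $M(x,y)$, for varying $x$ and $y$, commute. For
$Y=u\,\mathrm{diag}(y)u^*$,
\[
\int_{U(N)}\!\!du\;F_{\pi\pi'}(Y)\,e^{-\frac2\lambda\Tr(EY)}
=\frac{\mathrm{const}}{\Delta(e)\Delta(y)}\sum_{\varsigma\in S_N}
\mathrm{sgn}(\varsigma)\Big(\prod_{j=1}^Ne^{-\frac2\lambda e_jy_{\varsigma(j)}}
M(e_j,y_{\varsigma(j)})\Big)_{\pi\pi'} .
\]
The constant is that of the Itzykson--Zuber formula, which is the case $k=0$.
\end{thrm}

\noindent In \cite{EPF} this is stated for $\lambda=2$ and as a series for large
$x_r,w_r$. The form above follows by scaling and analytic continuation.

\subsection{Sectors and norms}

Until sec.~\ref{sec:proof} we assume $0<|\lambda|\le\lambda_0$ and
$|\arg\lambda|\le\frac{2\pi}3$, and we put $\omega=e^{\frac\I2\arg\lambda}$. For
a scale $X\ge1$ we write $\br y=X+|y|$ and define open sectors
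\begin{align*}
K_i&=\tfrac{i+1}{10}X+\{|\arg(y/\omega)|<(85-5i)^\circ\},&&i=0,1,2,\\
W_i&=\tfrac{i+4}{10}X+\{|\arg y|<(10-2i)^\circ\},&&i=0,\dots,4 .
\end{align*}
We write $K_i(X)$, $W_i(X)$ when several scales occur. In the chain
\[
\{\mathrm{Re}(y/\omega)>0\}\supset K_0\supset K_1\supset K_2\supset W_0\supset
\dots\supset W_4\supset[X,\infty)
\]
each point $y$ of a set is at distance at least $\delta\br y$ from the
complement of the preceding set. In $\oint$ the sector lies to the left of the
contour. Let $\Gamma$ be the boundary of $\{|\arg(t/\omega)|<75^\circ\}$,
oriented upwards. On $\Gamma$ one has
$\mathrm{Re}(t^2/\lambda)=-\frac{\sqrt3}2|t|^2/|\lambda|$. The normalised
Gaussian
\[
d\gamma_x(y)=\frac{e^{(y-x)^2/\lambda}\,dy}{\I\sqrt{\pi\lambda}}
\]
is integrated over $x+\Gamma$ or, equivalently, upwards over $\partial K_2$.

For a function $f$ on a ray of fixed $\arg\lambda$, with values in a Banach
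space and with asymptotic series $\sum f_j\lambda^j$, we put
\[
\gn f=\sup_{l\ge0}\;\sup_{0<|\lambda|\le\lambda_0}\frac{\rho^l}{l!\,|\lambda|^l}
\Big\|f(\lambda)-\sum_{j<l}f_j\lambda^j\Big\| .
\]
The rules for this norm are collected in Lemma~\ref{lem:G}. Matrices carry the
operator norm on $\ell^\infty$. The letters $C,c,\delta,\rho,\lambda_1$ denote
positive absolute constants. By $\varepsilon$ we mean an absolute constant which
can be made arbitrarily small by decreasing $\rho$ and $\lambda_0$. Constants
$C_*$ may depend on $e_1$ and on the indices in \eqref{G}, but not on $N$ or
$\lambda$. Only the symbol $O_N$ hides a dependence on $N$.

\subsection{The intermediate field}

Write $m=m_N$, and let $F$ be the monomial in \eqref{G}. We may assume that $k$
is even. We pass to the bare field $Z_N^{1/2}\Phi$ and linearise the interaction,
as in the loop vertex expansion \cite{Riv07}. For $\lambda>0$,
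\[
e^{-\Tr((E-\frac\lambda2m)\Phi^2+\frac\lambda4\Phi^4)}
=\mathrm{const}\int dY\;e^{\Tr(\frac1\lambda(Y-E)^2+mY-Y\Phi^2)},
\]
where $Y-t$ is anti-self-adjoint for a fixed $t>0$. The $\Phi$-integral is now
Gaussian. It produces the weight of the $O(1)$ loop model \cite{Kos} and the
covariance
\begin{align}\label{cov}
\cW(y)=\prod_{i,j}(y_i+y_j)^{-1/2},\qquad
\br{\Phi_{\sa\sbb}\Phi_{\sbb'\sa'}}_Y=\int_{\I\omega\mathbb R}\frac{dw}{2\pi\I}\,
(Y-w)^{-1}_{\sa\sa'}(Y+w)^{-1}_{\sbb'\sbb},
\end{align}
where the $y_i$ are the eigenvalues of $Y$. Thus
\[
G_N=Z_N^{-k/2}\,\frac{\mathcal I[F]}{\mathcal I[1]},\qquad
\mathcal I[F]=\int dY\;e^{\Tr(\frac1\lambda(Y-E)^2+mY)}\,\cW(y)\br F_Y .
\]
Moving the $y_i$ to $\partial K_2$ continues $\mathcal I[F]$ to complex
$\lambda$. It is an entire function of the $e_j$.

For a list $\mathbf e$ of $d$ points and a symmetric function $f$ of $d$
variables we write
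\begin{align}\label{bracket}
[f]^{\mathbf e}_M=\frac1{\Delta(\mathbf e)}\int\prod_{e_j\in\mathbf e}
d\gamma_{e_j}(y_j)\,M(e_j,y_j)\;\Delta(y)f(y).
\end{align}
This is defined by continuity if points of $\mathbf e$ coincide. It takes values
in the commutative algebra generated by the $M(x,y)$. We omit $\mathbf e$ for
the full list $(e_1,\dots,e_N)$.

\begin{lemma}\label{lem:red}
Let $e_1,\dots,e_N$ be distinct. Up to a common factor which depends only on
$N$ and $\lambda$, one has $\mathcal I[1]=[\cW\prod_ie^{my_i}]_1$, and
$\mathcal I[F]$ is a sum of at most $(k-1)!!$ terms
\begin{align}\label{red}
\Big(\frac2\lambda\Big)^k\int_{(\I\omega\mathbb R)^{k/2}}\prod_{l=1}^{k/2}
\frac{dw_{2l}}{2\pi\I}\;\Res_{x_1=e_{\sa_1}}\cdots\Res_{x_k=e_{\sa_k}}
\Big(\Big[\cW\prod_ie^{my_i}\Big]_M\Big)_{\mathrm{id},\pi},
\end{align}
where $w_{2l-1}=-w_{2l}$.
\end{lemma}

\begin{proof}
By \eqref{cov}, each Wick pairing is an integral of a product
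$\prod_r(Y-w_r)^{-1}_{\sa_r\sa'_r}$. By invariance under diagonal unitaries it
contributes only if $\sa'$ is a rearrangement of $\sa$. The product is then
$(2/\lambda)^k$ times the indicated residue of some $F_{\mathrm{id},\pi}(Y)$.
Diagonalise $Y$ and apply Theorem~\ref{thm:EPF}.
\end{proof}

The limit of coinciding $e_j$ will be taken in sec.~\ref{sec:proof}.

\section{Planar solution via fixed point equation}\label{sec:planar}

Let $X=e_1$ and $\Omega=\mathbb C\setminus(-\overline{W_4})$. Consider on
$\Omega$ the equation
\begin{align}\label{z}
\frac{z''(x)}{z'(x)}=2\lambda\,z'(x)^2\sum_{j=1}^N
\frac{z'(e_j)}{(z(x)+z(e_j))^3},\qquad z(0)=0,\quad z'(0)=1 .
\end{align}
Up to normalisation, the inverse function of $z$ is the rational function which
solves the planar sector in \cite{GHW19,SW}. It is the finite-$V$ counterpart of
the function $J$ of \cite{GHW20}. The advantage of \eqref{z} is that it is
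invariant under rescaling of $z$, so that the anomalous dimension does no harm.
We define
\begin{align}\label{s}
s(x)=\sum_{j=1}^N\frac{2z'(e_j)\,z(x)^2}{z(e_j)\,(z(x)^2-z(e_j)^2)},\qquad
m_N=2\sum_{j=1}^N\frac{z'(e_j)}{z(e_j)} .
\end{align}

\begin{lemma}\label{lem:planar}
For $|\lambda|\le\lambda_1$ and $N\le\infty$, equation \eqref{z} has a unique
solution with $\br x|z''/z'|\le C|\lambda|$. It is holomorphic in $\lambda$. The
only poles of $s$ in $\Omega$ are the $e_j$, and each $j$ contributes the
residue $1$. One has $|s(x)|\le C\br x$ on $\Omega\setminus W_4$, and
$s(x)=m+O_N(|x|^{-7/4})$ at infinity. As $N\to\infty$, the function $s$
converges locally uniformly.
\end{lemma}

\begin{proof}
We take $g=z''/z'$ as the unknown, in the ball $\sup\br x|g|\le\epsilon_0$ with
a small absolute $\epsilon_0$. Let $Q(x,x')$ be the larger of $\br x/\br{x'}$
and its inverse. Integration along rays and circular arcs gives
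$z'(x)/z'(x')=\exp O(\epsilon_0\log2Q)$. The domain $\Omega$ is star-shaped with
respect to every point of $[0,\infty)$. Averaging $z'$ over a segment, we get
$z(x)=xz'(x)(1+O(\epsilon_0))$ and the case of the lower sign in
\begin{align}\label{zpm}
z(x)\pm z(e_j)=(x\pm e_j)\,z'(x_*)\,(1+O(\epsilon_0)).
\end{align}
Here $x_*$ is whichever of $x$ and $e_j$ has the larger modulus. The case of the
upper sign follows from $z(x)=xz'(x)(1+O(\epsilon_0))$ and
$|x+e_j|\ge\delta(\br x+e_j)$.

Hence the $j$th terms in \eqref{z} and in $s$ differ from
$2\lambda(x+e_j)^{-3}$ and from $2x^2/(e_j(x^2-e_j^2))$ by factors of modulus at
most $CQ_j^{1/4}$, where $Q_j=Q(x,e_j)$. From $e_j\ge\sqrt j$ we obtain
\[
\sum_j\frac{Q_j^{1/4}}{(\br x+e_j)^3}\le\frac C{\br x},\qquad
\sum_j\frac{Q_j^{1/4}\br x^2}{e_j(\br x+e_j)^2}\le C\br x .
\]
So the rhs of \eqref{z} is a holomorphic map of $g$ with norm at most
$C|\lambda|$. By Cauchy's estimate it is a contraction of the ball of radius
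$\epsilon_0/2$. The statements on $s$ follow from \eqref{zpm}, from the second
sum, and from $|z(x)|\ge c|x|^{7/8}$ for large $x$. Finally, by dominated
convergence every locally uniform limit of the functions $g$ solves the equation
for $N=\infty$, whose solution is unique.
\end{proof}

\subsection{Removing the lowest modes}

For $1\le n\le N+1$ we call \emph{system $n$} the list
$\mathbf e_n=(e_n,\dots,e_N)$, of length $d_n$, together with the function
\[
s_n(x)=s(x)-\sum_{j<n}\frac{2e_j}{x^2-e_j^2}.
\]
We use it at the scales $X=e_n$ and $X=e_{n-1}$. Its poles in $\Omega$ are the
points of $\mathbf e_n$, and $|s_n(x)|\le C\br x$ on $\Omega\setminus W_4(X)$.
Indeed, the terms with $j\ge n$ are estimated as before. For $j<n$ the
subtracted term is regular at $e_j$. By the maximum principle on the disc
$|x-e_j|\le e_j/2$, it is bounded by $C(\br x/e_j)^{1/4}/e_j$, and there are at
most $X^2$ such terms.

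For $y\in K_0\setminus W_3$ the equation $x=y+\frac\lambda2s_n(x)$ has a unique
solution $x(y)=y+O(|\lambda|\br y)$. We denote the inverse map by $y(x)$. Let
$S_{+,n}$ be the primitive of $s_n$ which vanishes at $X/5$. Then $e^{S_{+,n}}$
is holomorphic in $K_0$, and its zeros are exactly $\mathbf e_n$. The Legendre
transform
\begin{align}\label{leg}
S_n(y)=S_{+,n}(x(y))-\frac{(x(y)-y)^2}\lambda\qquad\text{has}\qquad
S_n'(y)=s_n(x(y)).
\end{align}
On $K_0\setminus W_3$, both $S_n$ and $S_{+,n}$ are bounded by $C|y|^2$, and
their second derivatives are bounded by $C$.

Let $\varrho_n$ be the complex measure $(S_n'(y)-m)\frac{dy}{2\pi\I}$ on
$\partial W_3$. The substitution $y=y(x)$ shows that its total mass is $d_n$.
Put
\[
L_n(y)=\int\log(t-y)\,d\varrho_n(t),\qquad U_n=S_n-L_n .
\]
Then $L_n$ is holomorphic outside $W_3$. By Cauchy's formula $U_n'-m$ is the
Cauchy integral of $S_n'-m$ over $\partial K_0$, so $U_n$ is holomorphic in
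$K_0$. Up to constants, these functions do not depend on which of the two scales
is used. At infinity,
\begin{align}\label{infty}
e^{L_n}=(-y)^{d_n}\big(1+O_N(|y|^{-1/2})\big)\ \text{ outside }W_2,\qquad
e^{U_n}=O_N\big(|e^{my}y^{-d_n}|\big)\ \text{ in }K_1 .
\end{align}

\begin{lemma}\label{lem:step}
Up to additive constants,
\begin{gather}
U_1(y)=my-L_1(-y),\label{parity}\\
L_n-L_{n+1}=\log(e_n-y)+\psi_n,\qquad
U_n-U_{n+1}=-\log(e_n+y)+\varphi_n .\label{step}
\end{gather}
At the scale $X=e_n$, the functions $\varphi_n$ on $\overline{K_1}$ and $\psi_n$
outside $W_2$ are holomorphic in $y$ and in $|\lambda|\le\lambda_1$, and are
bounded by $C|\lambda|(X/\br y)^{3/4}$.
\end{lemma}

\begin{proof}
Regard $x$ as a function of $z$ near $0$. Equation \eqref{z} says
\[
\frac{d^2x}{dz^2}=-2\lambda\sum_j\frac{z'(e_j)}{(z+z(e_j))^3}.
\]
Comparison with \eqref{s} shows that $\frac\lambda2s$ is the even part of
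$x(z)$. So $y=x-\frac\lambda2s$ is odd in $z$, and $S_1'$ is even in $y$. Now
$S_1'$ is defined on the whole connected region outside $\pm W_3$. Cauchy's
formula there gives $S_1'(y)-m=L_1'(y)+L_1'(-y)$, which is \eqref{parity}.

Next interpolate linearly between $s_{n+1}$ and $s_n$. Because \eqref{leg} is
stationary in $x$, its derivative with respect to the interpolation parameter is
$\log\frac{e_n-x}{e_n+x}$, taken at a point $x=y+O(|\lambda|\br y)$. Hence, up
to a constant,
\[
S_n-S_{n+1}=\log\frac{e_n-y}{e_n+y}+O\Big(\frac{|\lambda|X}{\br y}\Big).
\]
Split the remainder into its Cauchy integrals $\varphi_n$ over $\partial K_0$
and $\psi_n$ over $\partial W_3$. They obey the stated bounds, and \eqref{step}
follows from Liouville's theorem applied to the derivatives.
\end{proof}

Equation \eqref{parity} says that $U_1$ is the mean field generated by $\cW$.
This is the only place where the equation \eqref{z} is used as an identity.

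\section{The linear problem}\label{sec:lin}

We now study the bracket \eqref{bracket} with $\cW\prod_ie^{my_i}$ replaced by
$\prod_ie^{U_n(y_i)}$. A \emph{twist} is a matrix-valued function
\[
M(x,y)=1+\lambda\sum_{\emptyset\ne I\subset\{1,\dots,k\}}\frac{\chi_I(x)}{q_I(y)},
\qquad q_I(y)=\prod_{r\in I}(y-w_r),\qquad w_r\notin K_0,
\]
where the $\chi_I$ are holomorphic in $x\in K_1$ and $|\lambda|\le\lambda_1$.
Its size is
\[
|\chi|=\sup_{x,\lambda}\sum_I\|\chi_I(x)\|\,(\delta_0|x|)^{-|I|} .
\]
Here $\delta_0$ is a small absolute constant, chosen so that
$|y-w_r|\ge4\delta_0|x|$ for all pairs $(x,y)$ which occur below. If all $x_r$
and $w_r$ lie outside $K_0$, then \eqref{M} is a twist with
$\|\chi_I(x)\|\le C_k|x|^{-|I|}$. We fix an absolute constant $A$ such that, for
$k=1$, this twist has size at most $\frac12AX^{-2}$.

\begin{prop}\label{prop:lin}
Let $X=e_n$. Take either system $n$ with $\varphi=0$, or system $n+1$ with
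$\varphi=u\varphi_n$ and $0\le u\le1$, and drop the index of the system. Let
$|\chi|\le A$ and $b\notin K_1$. There is exactly one matrix-valued polynomial
$p$ of degree at most $d$, with $p(b)=1$, such that
\[
H(x)=\int d\gamma_x(y)\;M(x,y)\,e^{U(y)+\varphi(y)+L(b)}\,\frac{p(y)}{y-b}
\]
vanishes on $\mathbf e$, with multiplicities. Put
\[
\kappa_M(y,b)=\frac{e^{L(b)-L(y)}p(y)-1}{y-b},\qquad h_M(x,b)=e^{-S_+(x)}H(x).
\]
Then, for $\alpha\in\{\frac14,\frac34\}$, $y\notin W_1$ and $x\in W_1$,
\begin{align}\label{kappa}
\gn{\kappa_M(y,b)}\le\varepsilon\br y^{-\alpha}\br b^{\alpha-1},\qquad
\gn{h_M(x,b)-\tfrac1{x-b}}\le\varepsilon\br x^{-\alpha}\br b^{\alpha-1}.
\end{align}
If moreover $\|\chi_I(x)\|\le C_*|x|^{-|I|}$ and $X\le C_*$, then
\begin{align}\label{kappadiff}
\gn{\kappa_M(y,b)-\kappa_1(y,b)}\le C_*\br y^{-3/4}\br b^{-3/4}.
\end{align}
\end{prop}

\begin{proof}
We allow $p(b)=\beta\in\{0,1\}$, replace the $1$ in $\kappa$ by $\beta$, and
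derive an a priori estimate for any solution. Put
\[
\hat f(y)=\frac\beta{y-b}+\kappa(y),\qquad
f=e^{U+\varphi+L(b)}\frac p{y-b}=e^{S+\varphi}\hat f,\qquad
\mathsf A=\sup_{K_2\setminus W_1}\br y^\alpha\|\hat f(y)\| .
\]
By \eqref{infty}, $\kappa=O_N(1/|y|)$ outside $W_2$. Likewise $h$ is holomorphic
and $O_N(1/|x|)$ in $\overline{W_0}$, because $H$ vanishes at the zeros of
$e^{S_+}$.

The function $f$ is holomorphic and of exponential type in $K_2$, and $W_1$ is
narrow. The Phragm\'en--Lindel\"of principle in $W_1$, applied to $e^{-Cy^2}f$,
gives the crude bound
\begin{align}\label{crude}
\|f(y)\|\le C\mathsf A\,e^{C|y|^2}\qquad\text{on }K_2 .
\end{align}
We call a term at the point $x$ \emph{negligible} if it is
$O(\mathsf Ae^{-c|x|^2/|\lambda|})$. For small $\lambda_0$, a negligible term
stays negligible after multiplication by $e^{C|x|^2}$.

The idea is to express $h$ through $\hat f$ on a contour where $\hat f$ is well
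controlled, and $\hat f$ through $h$ on a contour where $h$ is well controlled.
No domain of analyticity is then lost.

\medskip\noindent\emph{Step 1: from $\hat f$ to $h$.}
Let $x\in\partial W_0$ and $y=y(x)$. We integrate over $y+\Gamma$. By
\eqref{leg},
\[
S(y+t)+\frac{(y+t-x)^2}\lambda=S_+(x)+\frac{t^2}\lambda+R(y,t),\qquad
R(y,t)=S(y+t)-S(y)-tS'(y).
\]
For $|t|\le\delta|x|$ one has $y+t\in K_2\setminus W_1$ and $|R|\le C|t|^2$. The
rest of the contour is negligible by \eqref{crude}. So $h=T\hat f$ on
$\partial W_0$ up to a negligible term, where
\[
(T\hat f)(x)=\int_{t\in\Gamma,\ |t|\le\delta|x|}d\gamma_0(t)\;
e^{R(y,t)+\varphi(y+t)}M(x,y+t)\hat f(y+t).
\]

\medskip\noindent\emph{Step 2: inverting the Gaussian.}
Put $H_I(x)=\int d\gamma_x\,f/q_I$ and $h_I=e^{-S_+}H_I$, including
$I=\emptyset$. Let $y\in\partial W_2$, $x=x(y)$ and
$t_\pm=x-y\pm\delta|y|\omega$. Carrying out the $t$-integral first, we find
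\begin{align*}
&\frac1{\sqrt{\pi\lambda}}\int_{t_-}^{t_+}dt\;e^{-t^2/\lambda}H_\emptyset(y+t)\\
&\qquad=\frac1{2\pi\I}\int\frac{f(y')\,dy'}{y'-y}
\Big(e^{((y'-y-t_-)^2-t_-^2)/\lambda}-e^{((y'-y-t_+)^2-t_+^2)/\lambda}\Big).
\end{align*}
We integrate the second term over $y+t_++\Gamma$. For the first term we move the
contour from there to $y+t_-+\Gamma$, which picks up the residue $f(y)$. Both
remaining integrals are negligible, by \eqref{crude} and
$\mathrm{Re}(t_\pm^2/\lambda)\ge c|y|^2/|\lambda|$. Using \eqref{leg} again, we
get $\hat f=T^-h_\emptyset$ on $\partial W_2$ up to a negligible term, where
\[
(T^-g)(y)=\frac{e^{-\varphi(y)}}{\sqrt{\pi\lambda}}
\int_{-\delta|y|\omega}^{\delta|y|\omega}dt\;
e^{-t^2/\lambda+S_+(x+t)-S_+(x)-tS_+'(x)}\,g(x+t).
\]

\medskip\noindent\emph{Step 3: inverting the twist.}
Fix $x_0\in\partial W_2$ and work in the disc $|x-x_0|\le3\delta|x_0|$, which
lies in $W_1\setminus W_3$. Differentiation under the integral gives, for
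$r\in I$,
\[
(y(x)-w_r)\,h_I=h_{I\setminus r}+\tfrac\lambda2h_I',\qquad\text{while}\qquad
h_\emptyset=h-\lambda\sum_{I\neq\emptyset}\chi_Ih_I .
\]
Take $r=\max I$, and let $\mathbf g$ be the vector with components
$(2\delta_0|x_0|)^{|I|}h_I$, $I\ne\emptyset$, in the maximum norm. The
undifferentiated terms define a matrix of norm at most $\frac12$, provided that
$|\lambda|A\le1$. Therefore
\[
\mathbf g=\mathbf Bh+\lambda\mathbf D\mathbf g',\qquad
\|\mathbf B\|\le1,\quad\|\mathbf D\|\le C/|x_0|,
\]
with holomorphic $\mathbf B,\mathbf D$ and with constants independent of $k$.
Iteration gives
\[
\mathbf g=\sum_{l<l_*}(\lambda\mathbf D\partial)^l\mathbf Bh
+(\lambda\mathbf D\partial)^{l_*}\mathbf g .
\]
By Cauchy's estimate, $(\mathbf D\partial)^l$ has norm at most
$(C_1l/|x_0|^2)^l$ when the radius of the disc shrinks to $2\delta|x_0|$, with
an absolute constant $C_1$. We choose
$l_*=\lfloor|x_0|^2/(e^2C_1|\lambda|)\rfloor$. Since
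$\|\mathbf g\|\le C\mathsf Ae^{C|x_0|^2}$ by \eqref{crude}, the last term is
negligible. Inserting the finite sum into the formula for $h_\emptyset$ defines
an operator $Q$ such that $h_\emptyset=Qh$ on the smaller disc, up to a
negligible term. Taking $x_0=y$, we obtain $\hat f=T^-Qh$ on $\partial W_2$ up
to a negligible term.

\medskip\noindent\emph{Step 4: the closed system.}
The function $\kappa$ is holomorphic outside $W_3$, the functions $h$ and
$\beta/(x-b)$ are holomorphic in $W_0$, and all three decay. Cauchy's formula
gives
\begin{align}\label{closed}
\begin{split}
h(x)-\frac\beta{x-b}&=\oint_{\partial W_0}\frac{dt}{2\pi\I}\,
\frac{h(t)-\hat f(t)}{t-x},\qquad x\in W_1,\\
\kappa(y)&=\oint_{\partial W_2}\frac{dt}{2\pi\I}\,
\frac{\hat f(t)-h(t)}{y-t},\qquad y\notin W_1 .
\end{split}
\end{align}
Up to negligible terms, the numerators are $(T-1)\hat f$ and $(T^-Q-1)h$. They
involve $\hat f$ only on $K_2\setminus W_1$ and $h$ only on $W_1$.

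Let $\xi$ be the pair of left-hand sides in \eqref{closed}, and let $\xi_0$ be
the pair with both entries $\beta/(\,\cdot-b)$. We use the supremum norms with
weight $\br{\,\cdot\,}^\alpha$, so that
$\|\xi_0\|\le C\beta\br b^{\alpha-1}$. The Cauchy integrals in \eqref{closed}
are bounded for these norms, since $0<\alpha<1$ and
$|t-x|\ge c(\br t+\br x)$. By Lemma~\ref{lem:G}(d,e), the operators $T$, $T^-$
and $Q$ have bounded norm $\gn\cdot$, and at order $\lambda^0$ they are the
identity. With Lemma~\ref{lem:G}(b) we arrive at
\begin{align}\label{fix}
\xi=\mathbf T(\xi+\xi_0)+\mathbf r,\qquad\gn{\mathbf T}\le\varepsilon,\qquad
\|\mathbf r\|\le Ce^{-c/|\lambda|}(\|\xi\|+\|\xi_0\|).
\end{align}
Since $\|\xi\|$ is finite, it follows that $\|\xi\|\le\|\xi_0\|$. For $\beta=0$
this gives $p=0$. The conditions on $p$ form a square linear system, so for
$\beta=1$ there is exactly one solution. Now Lemma~\ref{lem:G}(b,c) gives
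$\gn{\mathbf r}\le\varepsilon\|\xi_0\|$, and the Neumann series for \eqref{fix}
yields \eqref{kappa}.

For \eqref{kappadiff} we subtract the equations \eqref{fix} for $M$ and for $1$.
The operator $Q-1$, and the difference of the two operators $T$, gain a factor
$C_*|x|^{-2}$. So they map functions of weight $\frac14$ to functions of weight
$\frac34$, and the negligible terms also decay faster than any power. We
estimate these sources by \eqref{kappa} with $\alpha=\frac14$, and invert
$1-\mathbf T$ with $\alpha=\frac34$.
\end{proof}

For a twist with commuting values put
$\tau=[\prod_ie^{U(y_i)+\varphi(y_i)}]_M^{\mathbf e}$. The next statement is the
usual formula for ratios of characteristic polynomials \cite{FS}. We set
\begin{align}\label{kappanu}
\nu=\sum_i\delta_{y_i}-\varrho,\quad
D(y)=\exp\int\log(t-y)\,d\nu(t),\quad
\kappa_\nu(a,b)=\frac{D(a)/D(b)-1}{a-b}.
\end{align}

\begin{cor}\label{cor:det}
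The matrix $\tau$ is invertible. The expectation
$\mathbb E f=\tau^{-1}[f\prod_ie^{U+\varphi}]^{\mathbf e}_M$ satisfies
\[
\mathbb E\det\big(\kappa_\nu(a_i,b_j)\big)_{i,j\le l}
=\det\big(\kappa_M(a_i,b_j)\big)_{i,j\le l}
\qquad(a_i\notin W_1,\ b_j\notin K_1).
\]
\end{cor}

\begin{proof}
The matrix $\tau$ is the determinant, over the commutative algebra, of the
linear system for $p$. So it is invertible. Evaluate the functions
$1,y,\dots,y^{d-1}$ and $1/(y-b_j)$ at the points $y_1,\dots,y_d,a_1,\dots,a_l$.
The resulting determinant is
\[
\Delta(y)\det\Big(\frac1{a_i-b_j}\prod_r\frac{y_r-a_i}{y_r-b_j}\Big).
\]
Integrate its first $d$ rows as in \eqref{bracket}. The Schur complement of the
integrated block has the entries $p(a_i)/(a_i-b_j)$, where $p$ is the polynomial
belonging to $b_j$. This proves the claim with $1/(a-b)$ added to both kernels,
for every $l$. Expansion in minors removes the added term.
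\end{proof}

\section{Wave function renormalisation}\label{sec:Z}

Let $\theta_n(M)=[\prod_ie^{U_n}]^{\mathbf e_n}_M\big/[\prod_ie^{U_n}]^{\mathbf e_n}_1$,
so that $\theta_{N+1}=1$. We define
\begin{align}\label{Z}
Z_N^{1/2}=\theta_1(M_0),\qquad M_0(x,y)=1+\frac\lambda{2xy}.
\end{align}
By Corollary~\ref{cor:det} this function is holomorphic and has no zeros. It is
real for $\lambda>0$ and tends to $1$ as $\lambda\to0$, so it is positive for
$\lambda>0$.

\begin{prop}\label{prop:Z}
Let $M$ be given by \eqref{M}, with $|x_r|\le R$ and $w_r\in\I\omega\mathbb R$.
If $e_n$ is large enough, depending only on $k$ and $R$, then
\[
\gn{Z_N^{-k/2}\theta_n(M)}\le C_{k,R,n}\prod_{r=1}^k(2+|w_r|)^{1/4}.
\]
\end{prop}

\begin{proof}
We pass from system $j+1$ to system $j$ at the scale $X=e_j$, following
\eqref{step}.

First change the potential from $U_{j+1}$ to $U_{j+1}+\varphi_j$ along
$u\in[0,1]$. The logarithmic derivative of $\tau$ is
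$\mathbb E\sum_i\varphi_j(y_i)$. By Corollary~\ref{cor:det} this equals
\[
\oint_{\partial K_1}\frac{dy}{2\pi\I}\,\varphi_j(y)\big(L'(y)+\kappa_M(y,y)\big).
\]
Then add the point $e_j$ to the list and the factor $1/(y+e_j)$ to the weight.
Consider the determinant in the proof of Corollary~\ref{cor:det}, with $l=1$ and
$b=-e_j$, and integrate its last row too. This shows that $\tau$ is multiplied
by $h_M(e_j,-e_j)$ and by a scalar which does not depend on $M$. Hence
$\theta_j(M)=\theta_{j+1}(M)\,e^{\Theta_j(M)}$, with
\begin{align}\label{Theta}
\Theta_j(M)=\log\frac{h_M(e_j,-e_j)}{h_1(e_j,-e_j)}\Big|_{u=1}
+\int_0^1du\oint_{\partial K_1}\frac{dy}{2\pi\I}\,
\varphi_j(y)\,(\kappa_M-\kappa_1)(y,y).
\end{align}

The rhs of \eqref{Theta} makes sense for every twist with $|\chi|\le A$,
commuting or not. It is holomorphic in $\chi$ and vanishes at $\chi=0$. By
\eqref{kappa} and Lemma~\ref{lem:step} it obeys $\gn{\Theta_j}\le\varepsilon$.
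By Cauchy's estimate, for $|\chi|\le A/2$ it is the sum of a term linear in
$\chi$, of norm at most $\varepsilon|\chi|$, and a remainder of norm at most
$C|\chi|^2$.

Let $\vartheta_j(x_1,w_1)$ be the value of $\Theta_j$ for the scalar twist
\eqref{M} with $k=1$. Then $\gn{\vartheta_j}\le\varepsilon e_j^{-2}$. This
function is holomorphic for $|x_1|,|w_1|<e_j/20$, so the Schwarz lemma gives
\begin{align}\label{schwarz}
\gn{\vartheta_j(x_1,w_1)-\vartheta_j(0,0)}\le\frac\varepsilon{e_j^2}
\min\Big(1,\frac{|x_1|+|w_1|}{e_j}\Big).
\end{align}
For general $k$, the twist \eqref{M} has size $O_k(e_j^{-2})$. Its terms with
$|I|\ge2$ have size $O_k(e_j^{-4})$. Its terms with $|I|=1$ are diagonal
matrices, because two permutations which agree at all places but one are equal.
The linear part of $\Theta_j$ is additive in $I$ and acts on each matrix entry
separately. Consequently, for $j\ge n$,
\[
\Theta_j(M)=\mathrm{diag}_\pi\Big(\sum_{r=1}^k\vartheta_j(x_r,w_{\pi(r)})\Big)
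+O_k(e_j^{-4}).
\]
Now $\log Z_N^{1/2}=\sum_{j\le N}\vartheta_j(0,0)$. By \eqref{spec},
$\sum_je_j^{-4}$ converges and $\sum_je_j^{-2}\min(1,t/e_j)\le C\log(2+t)$.
Summing \eqref{schwarz}, we find
\[
\gn{\textstyle\sum_{j\ge n}\Theta_j(M)-\frac k2\log Z_N}\le
C_{k,R,n}+\varepsilon\sum_r\log(2+|w_r|).
\]
The constant $\varepsilon$ does not depend on $k$. Exponentiation with
Lemma~\ref{lem:G}(a) gives the claim.
\end{proof}

\section{The Pfaffian expansion}\label{sec:Pf}

We now restore the weight $\cW$. A Pfaffian structure of the partition function
was found in \cite{BW}. Here we need an expansion around the planar solution.

We use system $n$ at the scale $X=e_n$, with $\varphi=0$. Consider the disjoint
union of two contours, with points $b\in\partial K_1$ and $a\in\partial W_1$. To
$b$ we attach $t=b$ and $\zeta=(2b)^{-1/2}$, and to $a$ we attach $t=-a$ and
$\zeta=(2a)^{-1/2}$. Define the antisymmetric kernel
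\[
\Pi(t,t')=\zeta\zeta'\,\frac{t-t'}{t+t'},\qquad|\Pi(t,t')|\le C|tt'|^{-1/2}.
\]
We call $\kappa$ \emph{admissible} if $|ab|^{3/4}\|\kappa(a,b)\|$ is bounded,
and then put
\begin{align}\label{P}
\cP_\Pi(\kappa)=\sum_{l\ge0}\frac1{l!}\oint\prod_{i=1}^l
\frac{da_i\,db_i}{(2\pi\I)^2}\,\kappa(a_i,b_i)\;\Pf\,\Pi(b_1,a_1,\dots,b_l,a_l).
\end{align}
By Hadamard's inequality, a Pfaffian of size $2l$ with entries bounded by $1$ is
at most $(2l)^{l/2}$. So \eqref{P} converges and is continuous in $\kappa$. The
same is true for any antisymmetric kernel bounded by $C|tt'|^{-3/8}$.

For fixed $N$ the kernel $\kappa_M=\mathbb E\kappa_\nu$ is admissible. Indeed,
by \eqref{infty} both $D(a)-1$ and $1/D(b)-1$ decay with the power $-\frac12$,
with constants polynomial in the $y_i$. The uniform bound \eqref{kappa},
however, is only homogeneous of degree $-1$. The logarithmic divergence which it
allows is removed by the next lemma.

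\begin{lemma}\label{lem:dress}
One has $\cP_\Pi(\kappa_1)\ne0$. There is an antisymmetric kernel $\Pi'$ with
$\gn{\Pi'(t,t')}\le C|tt'|^{-3/8}$ such that
$\cP_\Pi(\kappa_1+\kappa')=\cP_\Pi(\kappa_1)\,\cP_{\Pi'}(\kappa')$ for every
admissible $\kappa'$ with commuting values.
\end{lemma}

\begin{proof}
Let $\mathsf K(b,a)=-\mathsf K(a,b)=\kappa_1(a,b)$, and let $\mathsf K$ vanish
for two points on the same contour. The series \eqref{P} for $\kappa_1$ is the
expectation of $\exp(\frac12\xi\cdot\mathsf K\xi)$ for a Gaussian Grassmann
field $\xi$ with covariance $\Pi$. Hence
\begin{align}\label{grass}
\cP_\Pi(\kappa_1)^2=\det(1-\Pi\mathsf K),
\end{align}
and if this is non-zero, the factorisation holds with
$\Pi'=(1-\Pi\mathsf K)^{-1}\Pi$. These identities of finite-dimensional linear
algebra extend to the contour integrals through Riemann sums, by Hadamard's
inequality.

The kernel $\Pi$ does not decay in the ratio of its arguments, so we replace it
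by $\Pi_+=\Pi+\zeta\otimes\zeta=2\zeta\zeta't/(t+t')$. The operator
$\mathsf K(1-\Pi\mathsf K)^{-1}$ is antisymmetric, so its quadratic form
vanishes on $\zeta$. The formulae for a perturbation of rank one then give
\[
\det(1-\Pi_+\mathsf K)=\det(1-\Pi\mathsf K),\qquad
(1-\Pi_+\mathsf K)^{-1}\Pi_+=\Pi'+\zeta'\otimes\zeta',
\]
where $\zeta'=(1-\Pi\mathsf K)^{-1}\zeta$. This holds first for small multiples
of $\mathsf K$, and then by analytic continuation. Thus $\Pi'$ is the
antisymmetric part of $(1-\Pi_+\mathsf K)^{-1}\Pi_+$.

Consider the space of functions bounded by a multiple of $|t|^{-3/8}$. On this
space $\gn{\mathsf K}\le\varepsilon$, by \eqref{kappa} with both values of
$\alpha$. The operator $\Pi_+$ is bounded on it, because
\[
|\Pi_+(t,t')|\le\frac{C|t/t'|^{1/2}}{|t|+|t'|}\le C|t|^{-3/8}|t'|^{-5/8}.
\]
So $1-\Pi_+\mathsf K$ is invertible, and its determinant is non-zero. The
Neumann series, applied to the columns $\Pi_+(\cdot,t')$, gives the bound on
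$\Pi'$.
\end{proof}

The modes $j<n$ will be integrated separately. They see the modes $j\geq n$
through the following function of $\eta=(\eta_1,\dots,\eta_{n-1})$:
\begin{align}\label{cG}
\cG_M(\eta)=\frac1\cN\Big[\cW(y)\prod_ie^{my_i}\prod_{j<n}\Big(e^{m\eta_j}
\prod_i\frac{y_i-\eta_j}{y_i+\eta_j}\Big)\Big]^{\mathbf e_n}_M .
\end{align}

\begin{prop}\label{prop:G}
The partition function $\mathcal I[1]$ has no zeros. Let $M=1$, or let $M$ be as
in Proposition~\ref{prop:Z}, and let $2e_1\le e_n\le C_*$. There is a
holomorphic scalar function $\cN(\lambda)\ne0$, independent of $M$ and $\eta$,
such that for $\eta_j\in K_2(e_1)$
\begin{align}\label{Gbound}
\gn{Z_N^{-k/2}\cG_M(\eta)}\le C_*\prod_r(2+|w_r|)^{1/4}\prod_{j<n}e^{C|\eta_j|^2}.
\end{align}
The coefficient of $\lambda^0$ in $\cG_1$ is $\prod_{j<n}e^{\Sigma(\eta_j)}$,
evaluated at $\lambda=0$, where $\Sigma(\eta)=m\eta+L_n(\eta)-L_n(-\eta)$.
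\end{prop}

\begin{proof}
By Lemma~\ref{lem:step}, the function $my-L_n(-y)-U_n(y)$ equals, up to a
constant,
\[
V_n(y)=\sum_{j<n}\big(\psi_j(-y)+\varphi_j(y)\big),\qquad|V_n(y)|\le C_*|y|^{-3/4}.
\]
Put $e^{v(y)}=e^{V_n(y)}\prod_{j<n}\frac{y-\eta_j}{y+\eta_j}$, and take at first
$\eta_j\notin\overline{K_1(e_n)}$. We insert $\sum_i\delta_{y_i}=\nu+\varrho_n$
into $\log\cW$. The function in the bracket \eqref{cG} becomes
\[
\mathrm{const}\cdot\prod_ie^{U_n(y_i)}\prod_{j<n}e^{\Sigma(\eta_j)}\,
\exp\Big(-\frac12\iint\log(y+y')\,d\nu\,d\nu+\int v\,d\nu\Big),
\]
with a non-zero constant which depends on neither $y$ nor $\eta$. By
Lemma~\ref{lem:pf}, the last factor is $\cP_\Pi(e^{v(b)-v(a)}\kappa_\nu)$, where
for the moment the $a$-contour lies between $\partial K_1$ and $\partial K_2$.

The Pfaffian in \eqref{P} is antisymmetric in the $b_i$, so
$\prod_i\kappa_\nu(a_i,b_i)$ may be replaced by $\frac1{l!}\det\kappa_\nu$.
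Corollary~\ref{cor:det} then gives
\[
\mathbb E\,\cP_\Pi\big(e^{v(b)-v(a)}\kappa_\nu\big)
=\cP_\Pi\big(e^{v(b)-v(a)}\kappa_M\big).
\]
To justify the exchange of sum and expectation, restrict the $y_i$ to a bounded
part of $\partial K_2$. The determinant identity is unaffected and the series
converges uniformly. When the restriction is removed, $\tau$ converges, and so
does $\mathbb E\kappa_\nu$ in the norm of admissible kernels.

We now move the $a$-contour to $\partial W_1(e_n)$. Both sides are then
holomorphic in each $\eta_j$ on the connected set
$K_2(e_1)\setminus W_0(e_1)$. Let $\cN$ be the product of the above constant,
$[\prod_ie^{U_n}]^{\mathbf e_n}_1$ and $\cP_\Pi(\kappa_1)$. It is non-zero by
Corollary~\ref{cor:det} and Lemma~\ref{lem:dress}. It is holomorphic in
$\lambda$, since small rotations of the contours do not change it. We obtain
\begin{align}\label{Gformula}
\cG_M(\eta)=\theta_n(M)\prod_{j<n}e^{\Sigma(\eta_j)}\;\cP_{\Pi'}(\kappa'),\qquad
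\kappa'=e^{v(b)-v(a)}\kappa_M-\kappa_1 .
\end{align}
For $n=1$ and $M=1$ the same computation applies, with $v=0$ and $\kappa'=0$. It
shows $[\cW\prod_ie^{my_i}]_1=\cN\ne0$, which is the first claim.

It remains to estimate \eqref{Gformula}. Let $|\eta|=1+\sum_j|\eta_j|$. On the
contours,
\[
|e^{v(b)-v(a)}-1|\le C_*|\eta|^{1/2}\big(|a|^{-1/2}+|b|^{-1/2}\big).
\]
Together with \eqref{kappa} and \eqref{kappadiff}, this gives
$\gn{\kappa'(a,b)}\le C_*|\eta|^{1/2}|ab|^{-3/4}$. By Hadamard's inequality and
Lemma~\ref{lem:G}(a),
\[
\gn{\cP_{\Pi'}(\kappa')}\le\sum_l\frac{(2l)^{l/2}}{l!}\big(C_*|\eta|^{1/2}\big)^l
\le C_*e^{C_*|\eta|}.
\]
Furthermore, Lemma~\ref{lem:step} gives
\begin{align}\label{Sigma}
e^{\Sigma(\eta)}=e^{S_1(\eta)-S_1(0)}\prod_{j<n}\frac{e_j+\eta}{e_j-\eta}\,
e^{\psi_j(-\eta)-\psi_j(\eta)} .
\end{align}
Outside $W_0(e_1)$ this is holomorphic in $|\lambda|\le\lambda_1$ and bounded by
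$C_*e^{C|\eta|^2}$. With Proposition~\ref{prop:Z} we get \eqref{Gbound} for
$\eta_j\notin W_0(e_1)$.

By \eqref{cG}, $\cG_M$ is holomorphic and of exponential type in
$\eta_j\in K_2(e_1)$. We apply the Phragm\'en--Lindel\"of principle in
$W_0(e_1)$, one variable at a time, to the remainders in the definition of
$\gn\cdot$. This extends \eqref{Gbound} to all of $K_2(e_1)$. The last claim
holds because $\kappa'=O(\lambda)$.
\end{proof}

\section{Proof of Borel summability}\label{sec:proof}

Fix the monomial $F$. Choose $n$ with $e_{n-1}<e_n$, larger than all indices of
$F$, and so large that Propositions~\ref{prop:Z} and \ref{prop:G} apply with
$R=1+\max_re_{\sa_r}$. Let $N\ge n$. We let $\mathbf e'=(e_1,\dots,e_{n-1})$
vary in a polydisc of radius $\frac1{20}$ around its true value. The quantities
$m$, $Z_N$, $\cN$ and system $n$ are kept fixed. With the normalisation of
Lemma~\ref{lem:red}, put
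\[
\hat{\mathcal I}[F]=Z_N^{-k/2}\,\cN^{-1}\prod_{j<n\le i}(e_i-e_j)\;\mathcal I[F].
\]
Then $G_N=\hat{\mathcal I}[F]/\hat{\mathcal I}[1]$ at the true value of
$\mathbf e'$.

\subsection{Numerator and denominator}

The function $\hat{\mathcal I}[F]$ is holomorphic in $\mathbf e'$. Its value at
the centre is therefore its mean over a torus. We choose the radii of this torus
pairwise different, so that the points of $\mathbf e'$ stay apart on it.
Lemma~\ref{lem:red} applies on the torus, also when points of $\mathbf e_n$
coincide, by continuity. Separating the first $n-1$ variables in
\eqref{bracket}, we get
\begin{align}\label{low}
\begin{split}
&\cN^{-1}\prod_{j<n\le i}(e_i-e_j)\Big[\cW\prod_ie^{my_i}\Big]_M\\
&\qquad=\frac1{\Delta(\mathbf e')}\int\prod_{j<n}d\gamma_{e_j}(\eta_j)\,
M(e_j,\eta_j)\;\Delta(\eta)\,\cW(\eta)\,\cG_M(\eta).
\end{split}
\end{align}

The factor $\cG_M$ is regular at $x_r=e_{\sa_r}$. So the residues in \eqref{red}
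come from the product of the $M(e_j,\eta_j)$. Expand the row $\mathrm{id}$ of
this product using \eqref{M}. A term contributes only if, for each $r$, the
second summand at position $r$ is chosen at least once. Before the first such
choice the Kronecker symbols have kept the value at position $r$ equal to $r$.
So this choice supplies a factor $\lambda/(\eta_j-w_r)$. The $k$ powers of
$\lambda$ cancel the prefactor in \eqref{red}, and
$|\eta_j-w_r|\ge c(2+|w_r|)$ for $\eta_j\in K_2(e_1)$. All other factors from
the $M(e_j,\eta_j)$ are bounded polynomials in $\lambda$.

We insert \eqref{Gbound} and integrate over $\eta_j\in e_j+\Gamma$ with
Lemma~\ref{lem:G}(d). This needs no further restriction on $\lambda_0$, because
the constant in the exponent of \eqref{Gbound} is absolute. The result has norm
at most $C_*\prod_r(2+|w_r|)^{-3/4}$. Since the $w_r$ come in pairs $\pm w$, it
is integrable. Hence
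\begin{align}\label{num}
\gn{\hat{\mathcal I}[F]}\le C_*,\qquad\gn{\hat{\mathcal I}[1]}\le C_*,
\end{align}
uniformly in $N$ and in $|\arg\lambda|\le\frac{2\pi}3$. A bounded holomorphic
function on a sector has the same limit at $0$ along all interior rays. By
induction on the order, the asymptotic coefficients do not depend on the ray.

These coefficients converge as $N\to\infty$. To see this, note that the
divergent quantities $m$, $L_n$ and $U_n$ have entered the final formulae only
through $S_n$, $S_{+,n}$, $\varphi_j$ and $\psi_j$. These converge locally
uniformly by Lemma~\ref{lem:planar}. The term $\mathbf r$ in \eqref{fix} has
vanishing asymptotic series, and all Neumann series and Pfaffian series are
series in quantities of order $\lambda$. So each coefficient arises from the
convergent functions by finitely many derivatives, products, integrals and sums
over $j$. The bounds proved above dominate these integrals and sums uniformly in
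$N$, and dominated convergence applies. For $\eta_j\in W_0(e_1)$ we use Vitali's
theorem in addition.

\subsection{The limit}

By \eqref{low} and Proposition~\ref{prop:G}, the coefficient of $\lambda^0$ in
$\hat{\mathcal I}[1]$ is
\[
\cW(\mathbf e')\prod_{j<n}\Big(\prod_{i<n}e^{2e_j/e_i}\prod_{n\le i\le N}
\frac{e_i-e_j}{e_i+e_j}\,e^{2e_j/e_i}\Big).
\]
This has a non-zero limit, because $e_{n-1}<e_n$ and $\sum_ie_i^{-3}<\infty$. By
\eqref{num}, $\hat{\mathcal I}[1]$ is therefore bounded away from zero for
$|\lambda|\le\lambda_*$, with some $\lambda_*>0$ independent of $N$.

By Proposition~\ref{prop:G} it has no zeros in the whole sector. Hurwitz's
theorem shows that no limit point of the normal family $\hat{\mathcal I}[1]$ has
a zero in the interior. After halving $\lambda_0$, we conclude that
$|\hat{\mathcal I}[1]|\ge1/C_*$ on $\mathbb S$, for all large $N$.

For small $|\lambda|$, the bound \eqref{gevrey} now follows from \eqref{num} and
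Lemma~\ref{lem:G}(a,b). For the remaining $\lambda\in\mathbb S$ it follows from
the boundedness of $G_N$ and from $|G_{N,j}|\le C_*^{j+1}j!$. At fixed $N$,
Laplace's method identifies the $G_{N,j}$ with the coefficients of the ribbon
graph expansion. They converge, since the coefficients of numerator and
denominator do. This proves (i) and the first part of (ii).

We now use the Nevanlinna--Sokal theorem \cite{Sok}. It states that a function
which is holomorphic in the disc $\mathrm{Re}(1/\lambda)>1/\lambda_0$, and
satisfies there a bound of the form \eqref{gevrey}, is the Borel sum of its
asymptotic series in that disc. The $G_N$ form a normal family on $\mathbb S$,
and every limit point satisfies \eqref{gevrey} with the coefficients $G_j$. So
all limit points coincide with the Borel sum. This proves (ii).

For $\lambda>0$ the $G_N$ are moments of probability measures, and each moment
is bounded in $N$. The measures are therefore tight in the product topology, and
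every limit point has the moments $G$. At first order, the fourth cumulant of
$\Phi_{11}$ comes only from the term $\frac\lambda4\Phi_{11}^4$ of the action,
and equals $-6\lambda/(2e_1)^4$. The cumulant is holomorphic in $\mathbb S$, so
its zeros are isolated. This proves (iii) and completes the proof of
Theorem~\ref{main}.\hfill$\square$

\section{Outlook}

Theorem~\ref{main} identifies the self-dual model at finite deformation
parameter with its renormalised perturbation series. The constant $\lambda_0$ is
small. The planar solution \cite{GHW20} suggests that the natural range on the
positive axis ends at $\frac1\pi$, and our contraction estimates do not reach
this value.

We have not tracked how $C_*$ depends on the number and the size of the indices.
In particular we do not show that the measure in (iii) is determined by its
moments. It would also be interesting to locate the singularities of the Borel
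transform, and to go beyond the self-dual point, where Theorem~\ref{thm:EPF} no
longer applies.

\appendix

\section{On the remainder estimates}

The following rules are standard. The use of optimal truncation, in part (e) and
in sec.~\ref{sec:lin}, is borrowed from analytic microlocal analysis \cite{Sj}.

\begin{lemma}\label{lem:G}
For sufficiently small $\rho$ and $\lambda_0$ the following holds.
\begin{enumerate}
\item[(a)] $\gn{fg}\le3\gn f\,\gn g$ for every bilinear product of norm at most
$1$. A homogeneous polynomial $P$ of degree $l$ satisfies
$\gn{P(f)}\le(3e)^l\|P\|\,\gn f^l$, where $\|P\|$ is its supremum on the unit
ball.
\item[(b)] If $f_0=0$, then decreasing the parameters from $(\rho',\lambda_0')$
to $(\rho,\lambda_0)$ multiplies $\gn f$ by at most
$\max(\rho,\lambda_0)/\rho'$.
\item[(c)] If $f$ is holomorphic in $|\lambda|\le\lambda_1$, then
$\gn f\le C\sup\|f\|$. If $\|f\|\le e^{-c/|\lambda|}$, then all $f_j$ vanish and
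$\gn f\le1$.
\item[(d)] Consider functions $g(t)$ which are holomorphic for $|t|\le\delta$,
and bounded by $e^{C|t|^2}$ there and on $\Gamma$. On these, the functional
$g\mapsto\int_\Gamma g\,d\gamma_0$ has bounded norm $\gn\cdot$, and its
coefficient of $\lambda^0$ is $g\mapsto g(0)$. The same holds for
$e^{-t^2/\lambda}dt/\sqrt{\pi\lambda}$ on $\omega\mathbb R$.
\item[(e)] Let $A_j$ be holomorphic in $|\lambda|\le\lambda_1$, with
$\|A_j\|\le(Bj)^j$ and $B\le C$. Put $l_*=\lfloor1/(e^2B|\lambda|)\rfloor$. Then
$\gn{\sum_{j<l_*}\lambda^jA_j}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $f^{[l]}$ be the remainder of order $l$. Then
$(fg)^{[l]}=\sum_{j<l}f_j\lambda^jg^{[l-j]}+f^{[l]}g$. Use
$\|f_j\|\le\gn f\,j!/\rho^j$ and $\sum_{j\le l}j!(l-j)!\le3\,l!$. By
polarisation, the multilinear form of $P$ has norm at most $e^l\|P\|$.

(b) is immediate from the definition, and (c) follows from Cauchy's estimate and
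$e^{-c/|\lambda|}\le l!(|\lambda|/c)^l$.

(d) The Taylor remainder of $g$ of order $2l$ is at most
$C(C|t|)^{2l}e^{C|t|^2}$ on the whole contour. Its integral is at most
$C^{l+1}l!|\lambda|^l$.

(e) The numbers $(Bj|\lambda|)^j$ decrease geometrically for $j\le l_*$. So for
$l\le l_*$ the terms with $l\le j<l_*$ add up to at most $C(Bl|\lambda|)^l$. For
$l>l_*$ one has $Bl|\lambda|\ge e^{-2}$, and each term with $l_*\le j<l$ is at
most $(e^2Bl|\lambda|)^l$. Finally, expand each $A_j$ to order $l-j$ in
$\lambda$.
\end{proof}

\section{A Pfaffian identity}

The following identity is a Pfaffian relative of the Borodin--Okounkov formula
\cite{BO}. Here the $a$-contour in \eqref{P} is the boundary of a sector whose
vertex and opening lie strictly between those of $K_1$ and $K_2$.

\begin{lemma}\label{lem:pf}
Let $\nu$ be a complex measure on $\overline{K_2}$ of total mass zero, with
$\int|y|^{1/2}d|\nu|<\infty$. Let $v$ be bounded and holomorphic on
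$\overline{K_1}$, and define $\kappa_\nu$ as in \eqref{kappanu}. Then
\begin{align}\label{pf}
\exp\Big(-\frac12\iint\log(y+y')\,d\nu(y)\,d\nu(y')+\int v\,d\nu\Big)
=\cP_\Pi\big(e^{v(b)-v(a)}\kappa_\nu\big).
\end{align}
\end{lemma}

\begin{proof}
On the contours $\log D(y)=O(|y|^{-1/2})$, so $\kappa_\nu$ is admissible. Both
sides of \eqref{pf} are continuous under approximation of $\nu$ by finite sums
of terms $\beta(\delta_y-\delta_{y'})$ with $\beta\in\mathbb C$. Tested on
holomorphic functions, such a term is a limit of sums of many small dipoles
$\delta_{t+\beta(y-y')/l}-\delta_t$, with $t$ running through $l$ equidistant
points of the segment $[y',y]$. So it suffices to take
$\nu=\sum_{i=1}^l(\delta_{\alpha_i}-\delta_{\beta_i})$, with distinct points
inside the $a$-contour.

We absorb $e^{v(b)}$ and $e^{-v(a)}$ into the factors $\zeta$ of $\Pi$. Treat
the $\alpha_i$ as points of type $b$ and the $\beta_i$ as points of type $a$.
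Let $\mathbf\Pi$ be the matrix of $\Pi$ at
$\alpha_1,\beta_1,\dots,\alpha_l,\beta_l$, and let
$\Lambda_{ji}=1/(\alpha_j-\beta_i)$. Cauchy's determinant and Schur's identity
$\Pf\big(\frac{t_i-t_j}{t_i+t_j}\big)=\prod_{i<j}\frac{t_i-t_j}{t_i+t_j}$ show
that the lhs of \eqref{pf} is $\Pf\,\mathbf\Pi/\det\Lambda$.

On the rhs, $D(y)=\prod_i(y-\alpha_i)/(y-\beta_i)$. Partial fractions and
evaluation at $a=\alpha_j$ give
\[
\kappa_\nu(a,b)=\sum_{i,j}\frac{(\Lambda^{-1})_{ij}}{(a-\beta_i)(b-\alpha_j)} .
\]
We integrate $\Pi$ against the functions $1/(b-\alpha_j)$ and $1/(a-\beta_i)$,
by residues. This reproduces $\mathbf\Pi$, with one exception. The kernel
$\Pi(b,a)$ has the pole $1/(b-a)$, and the $b$-contour encloses the $a$-contour.
So the entry $(\alpha_j,\beta_i)$ acquires the extra term $-\Lambda_{ji}$.

Let $\mathbf K$ be the antisymmetric matrix with the entries
$(\Lambda^{-1})_{ij}$ at $(\alpha_j,\beta_i)$. Then $\mathbf K^{-1}$ has the
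entries $-\Lambda_{ji}$ at these places, so the integrated covariance is
$\mathbf\Pi+\mathbf K^{-1}$. As in \eqref{grass}, the square of the rhs of
\eqref{pf} is
\[
\det\big(1-(\mathbf\Pi+\mathbf K^{-1})\mathbf K\big)
=\det\mathbf\Pi\,\det\mathbf K=\Big(\frac{\Pf\,\mathbf\Pi}{\det\Lambda}\Big)^2 .
\]
Both sides of \eqref{pf} are holomorphic in the points and equal $1$ when all
$\alpha_i=\beta_i$. This fixes the sign.
\end{proof}

\end{document}
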